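\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{ther}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newtheorem*{claim}{Claim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\G}{\Gamma}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\coker}{\operatorname{Coker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Alb}{\operatorname{Alb}}

\begin{document}
\title{Algebraic fibrations and the growth of homology torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
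L\"uck conjectured that, along a tower of finite regular covers of a closed aspherical manifold of even dimension, the torsion in homology grows subexponentially in the degree. We prove this for all towers that are cofinal in the profinite topology, for three classes of closed manifolds: arithmetic complex hyperbolic manifolds of simplest type in every dimension, arithmetic real hyperbolic $4$--manifolds, and K\"ahler surfaces with residually finite fundamental group and positive virtual first Betti number. The main tool is a bound on torsion growth in terms of the $L^2$--Betti numbers of the kernel of an algebraic fibration. Congruence towers are not covered.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The subject of this paper is the size of the torsion in the homology of finite covers of K\"ahler and hyperbolic manifolds. Let $X$ be a finite connected CW complex with fundamental group $G$. A \textit{tower} is a nested sequence of finite index normal subgroups $G_i\unlhd G$ with trivial intersection. If $X_i\to X$ are the corresponding covers, the \textit{torsion growth} in degree $j$ is
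\[ t_j=\limsup_{i\to\infty}\frac{\log|\Tor H_j(X_i;\Z)|}{[G:G_i]}. \]
The even--dimensional case of \cite[Conjecture 1.12]{Lu13} reads as follows.

\begin{conjecture*}[L\"uck] If $X$ is a closed aspherical manifold of even dimension, then $t_j=0$ for every $j$ and every tower. \end{conjecture*}

For congruence towers of arithmetic manifolds this prediction is also part of the conjecture of Bergeron and Venkatesh \cite{BV13}. For arbitrary aspherical manifolds, L\"uck's conjecture and the Singer conjecture cannot both be true \cite{AOS21}, so the locally symmetric case is of particular interest.

Vanishing of torsion growth is known in the presence of a nontrivial elementary amenable normal subgroup \cite{Lu13}, for groups generated by chains of commuting elements \cite{AGN17}, in a range of degrees for many nonuniform lattices of higher rank \cite{ABFG25}, and in degree one for cocompact lattices of higher rank \cite{Sl26}. None of these results applies in negative curvature. The abelian covers of a fixed complex are governed by Mahler measures \cite{Le14}, but they do not form a tower. To our knowledge, the limit has not been computed before for any closed negatively curved manifold of even dimension greater than two.

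Call a tower \textit{profinitely cofinal} if every finite index subgroup of $G$ contains some $G_i$. Our main result is the following.

\begin{ther}\label{thm:main} Let $X$ be a closed manifold which is either
\begin{enumerate}
\item complex hyperbolic, of any dimension, and arithmetic of simplest type; or
\item real hyperbolic, of dimension $4$, and arithmetic.
\end{enumerate}
Then $t_j=0$ for every $j$ and every profinitely cofinal tower.
\end{ther}

Equivalently, for each $\varepsilon>0$ there is a finite cover $X_\varepsilon$ such that every finite regular cover $X'\to X$ that factors through $X_\varepsilon$ satisfies $|\Tor H_*(X';\Z)|\le e^{\varepsilon\deg(X'/X)}$. So the conjecture holds for these manifolds when the limit is taken over the directed set of all finite regular covers. The proof applies to many other towers (see the remarks at the end of Section \ref{sec:real}). It does not apply to all of them, and in particular we prove nothing about congruence towers.

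Our starting point is the observation of Friedl and Vidussi \cite{FV21}, based on Delzant's theorem \cite{De10}, that most K\"ahler groups virtually \textit{algebraically fiber}: a finite index subgroup maps onto $\Z$ with finitely generated kernel. They use such fibrations to study coherence. We use them to compress a large cover onto one fiber. This cannot be enough by itself, because hyperbolic $3$--manifolds virtually fiber and are expected to have $t_1=\operatorname{vol}/6\pi$ (see \cite{Le18}). The next theorem identifies the missing condition.

\begin{ther}\label{thm:crit} Let $X$ be a finite connected CW complex, let $\chi\colon G\to\Z$ be an epimorphism, and let $Y\to X$ be the associated infinite cyclic cover. Assume that $Y$ is homotopy equivalent to a CW complex with finite $j$--skeleton. Then there is a constant $\kappa$ such that
\[ t_j\le \kappa\cdot b_j^{(2)}(Y) \]
for every tower with $[\Z:\chi(G_i)]\to\infty$.
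\end{ther}

Here $b^{(2)}_j(Y)$ is the $L^2$--Betti number of the universal cover of $Y$ with respect to $\pi_1(Y)=\ker\chi$. For $j=1$ the finiteness assumption says exactly that $\chi$ is an algebraic fibration.

In the K\"ahler setting the real part of a holomorphic $1$--form provides the fibration. Its imaginary part makes the fiber fiber once more, and this kills the $L^2$--Betti numbers. Together with Delzant's theorem, this leads to the following.

\begin{ther}\label{thm:kahler} Let $X$ be a compact K\"ahler manifold with residually finite fundamental group $G$, and fix a profinitely cofinal tower.
\begin{enumerate}
\item If $G$ has positive virtual first Betti number, then $t_1=0$. If moreover $X$ is a surface, then $t_j=0$ for all $j$.
\item If some finite cover of $X$ has finite Albanese map, then $t_j=0$ for all $j$. This is the case when $X$ is aspherical and $G$ is virtually RFRS.
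\end{enumerate}
\end{ther}

For real hyperbolic manifolds the fibration is supplied by Kielak's theorem \cite{Ki20}, and the work lies in the $L^2$--Betti number. In dimension three $b_1^{(2)}(\ker\chi)$ is the Thurston norm of $\chi$ (see \cite{FL19}). We show that this quantity disappears from dimension four on.

\begin{ther}\label{thm:real} Let $\G$ be a cocompact arithmetic lattice of simplest type in $O(n,1)$, with $n\ge4$. Then $b_1^{(2)}(\ker\chi)=0$ for every homomorphism $\chi\colon\G\to\Z$. Consequently, if $\G$ is torsion--free, $\HH^n/\G$ has $t_1=0$ for every profinitely cofinal tower.
\end{ther}

\subsection*{Structure of the paper} Section \ref{sec:crit} contains the proof of Theorem \ref{thm:crit}, and a variant in degree one for groups that map onto $\Z^2$ or onto a Fuchsian group. Section \ref{sec:kahler} deals with Theorem \ref{thm:kahler} and the first case of Theorem \ref{thm:main}. Section \ref{sec:real} deals with Theorem \ref{thm:real} and the second case.

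\section{Algebraic fibrations and torsion}\label{sec:crit}

We begin with two estimates for integer matrices. The first is a standard bound, attributed to Gabber in \cite{So99}. The second refines it for matrices with entries of two very different sizes. All norms of vectors are $\ell^1$--norms, and $\|M\|$ denotes the largest norm of a row or column of $M$. Note that $\|\cdot\|$ is submultiplicative.

\begin{lemma}\label{lem:had} Let $M$ be an integer matrix of rank $\rho$, and let $\beta,B\ge1$.
\begin{enumerate}
\item If all columns have norm at most $B$, then $|\Tor\coker M|\le B^\rho$.
\item Let $I$ be a set of rows, of rank $\rho_1$, and $J$ a set of columns, of rank $\rho_2$, such that all entries in $I\times J$ vanish. Assume that the rows in $I$ and the columns in $J$ have norm at most $\beta$, and that all rows have norm at most $B$. Then
\[ |\Tor\coker M|\le(2\beta)^{\rho}\,B^{\rho-\rho_1-\rho_2}. \]
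\end{enumerate}
\end{lemma}

\begin{proof} The order of $\Tor\coker M$ divides every $\rho\times\rho$ minor, so (1) follows from Hadamard's inequality.

For (2), choose $\rho$ independent rows, $\rho_1$ of them in $I$, and $\rho$ independent columns, $\rho_2$ of them in $J$. They meet in a nonsingular submatrix. Expand its determinant along the $\rho_2$ columns from $J$; there are at most $2^\rho$ terms. In a nonzero term these columns are paired with rows outside $I$, and they give a minor of absolute value at most $\beta^{\rho_2}$. The complementary minor has $\rho_1$ rows from $I$ and $\rho-\rho_1-\rho_2$ other rows, so it is at most $\beta^{\rho_1}B^{\rho-\rho_1-\rho_2}$. Finally $\rho_1+\rho_2\le\rho$.
\end{proof}

We now fix the notation for the proof of Theorem \ref{thm:crit}. We may assume $j\ge1$. Let $N=\ker\chi$, choose $t\in G$ with $\chi(t)=1$, and let $C$ be the cellular chain complex of the universal cover of $X$. Choose one lift $e$ of each cell of $X$, and give the cell $ge$ the \textit{height} $\chi(g)$. We write $C[x,y]$ for the span of the cells with height in $[x,y]$. It is a finitely generated free $\Z N$--module.

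By assumption the identity of $Y$ is homotopic to a cellular map that sends the $j$--skeleton into a finite subcomplex. Lifting the homotopy gives a $\Z N$--linear map $h\colon C_*\to C_{*+1}$ and an integer $a\ge1$ such that $r_0=1-\partial h-h\partial$ satisfies
\begin{equation}\label{eq:dom} r_0(C_l)\subset C_l[-a,a]\qquad\text{for } l\le j. \end{equation}
We take $a$ so large that $\partial$ changes heights by at most $a$.

Given a finite index normal subgroup $G_i\unlhd G$, put
\[ N_i=N\cap G_i,\qquad q=[N:N_i],\qquad m=[\Z:\chi(G_i)], \]
so that $[G:G_i]=qm$. Let $A=\Z\otimes_{\Z N_i}C$. This is the chain complex of an infinite cyclic cover of $X_i$, whose deck group has a generator $\tau$ that raises heights by $m$. Each $\Z N$--linear map on $C$ induces a map on $A$. If the former is given by a finite matrix over $\Z N$, the norm of the latter is at most the sum of the absolute values of all the coefficients, whatever $i$ is. In particular $\|\partial\|$ is bounded independently of $i$.

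The map $r_0$ comes with no useful bound on its norm. The next lemma replaces it by a map that lowers heights one step at a time.

\begin{lemma}\label{lem:push} There are constants $T\ge a$ and $\kappa_0$, independent of $i$, and a chain map $r\colon A\to A$ homotopic to the identity, such that
\begin{enumerate}
\item $r$ is the identity on $A_j[-a,a]$;
\item $r$ maps $A_j[-a,m+a]$ into $A_j[-a,T]$, and this restriction has norm at most $\kappa_0^{m+1}$.
\end{enumerate}
\end{lemma}

\begin{proof} Let $p$ be the projection of $C$ onto the span of the cells of positive height, and put $f_0=1-\partial hp-hp\partial$. This chain map fixes the cells of height at most $-a$, and it agrees with $r_0$ on the cells of height greater than $a$. The remaining cells form finitely many $N$--orbits. By (\ref{eq:dom}) there is therefore $b\ge a$ such that $f_0$ sends every $j$--cell of height greater than $-a$ into $C_j[-b,b]$.

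The conjugates $f_n=t^nf_0t^{-n}$ are $\Z N$--linear and $\Z N$--homotopic to the identity, so they act on $A$. Let $n\ge a+b$. Then $f_n$ is the identity on $A_j[-a,a]$, and it maps $A_j[-a,n+b+1]$ into $A_j[-a,n+b]$. On $A_j[-a,n+b+1]$ it moves only cells with height in $(n-a,n+b+1]$, and there it is given by a conjugate of a fixed finite matrix over $\Z N$. So this restriction has norm bounded by a constant $\kappa_0$. Now take $r=f_{a+b}\circ f_{a+b+1}\circ\dots\circ f_{a+b+m}$ and $T=a+2b$.
\end{proof}

The first part of Lemma \ref{lem:had} would now give a bound of order $q\cdot m$ for the logarithm of the torsion, since we have about $q$ generators and relations of size exponential in $m$. This is no better than the trivial bound. The gain comes from showing that few of the large relations are needed.

\begin{proof}[Proof of Theorem \ref{thm:crit}] Fix $L\ge T$. Below, $\kappa$ denotes constants that depend on neither $i$ nor $L$. Let $Z$ and $Z'$ be the groups of cycles in $A_j[-a,a]$ and in $A_j[-a,T]$ respectively, and put
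\[ V_L=\partial A_{j+1}[-L,L],\qquad d_L(i)=\rk(Z'+V_L)-\rk V_L. \]
We will first prove the estimate
\begin{equation}\label{eq:est} \log|\Tor H_j(X_i;\Z)|\le \kappa\, qL+\kappa\, m\, d_L(i). \end{equation}

Let $E$ be the image of $H_j(A)$ in $H_j(X_i;\Z)$. The exact sequence
\[ 0\longrightarrow A\xrightarrow{\ \tau-1\ }A\longrightarrow C_*(X_i)\longrightarrow0 \]
shows that $H_j(X_i;\Z)/E$ embeds in $H_{j-1}(A)$. By (\ref{eq:dom}), $r_0$ induces a homomorphism
\[ H_{j-1}(A)\longrightarrow A_{j-1}[-2a,2a]\big/\partial A_j[-a,a], \]
which is injective because $r_0$ is homotopic to the identity. So Lemma \ref{lem:had}(1) gives $\log|\Tor H_{j-1}(A)|\le\kappa q$. It remains to bound $|\Tor E|$. Note that $Z$ maps onto $E$, again by (\ref{eq:dom}).

Let $M$ be the matrix with values in $A_j[-L-a,L+a]\oplus A_{j-1}[-2a,2a]$ that has the following columns:
\begin{itemize}
\item[(i)] $(\partial c,0)$, for each cell $c$ of $A_{j+1}[-L,L]$;
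\item[(ii)] $(r\partial c,0)$, for each cell $c$ of $A_{j+1}[0,m-1]$;
\item[(iii)] $(r\tau e-e,\partial e)$, for each cell $e$ of $A_j[-a,a]$.
\end{itemize}
The group of those $v$ for which $(v,0)$ lies in the image of $M$ is
\[ V=V_L+r\partial A_{j+1}[0,m-1]+(r\tau-1)Z. \]

\begin{claim} The kernel of $Z\to E$ is $Z\cap V$. \end{claim}

Since $r$ is a chain map homotopic to the identity, every element of $V$ is a cycle whose image in $X_i$ bounds. Conversely, assume that the image of $z\in Z$ bounds in $X_i$, and lift a bounding chain to $c\in A_{j+1}[0,m-1]$. Then $z-\partial c=(\tau-1)e$ for some $e\in A_j$. The left hand side lies in $A_j[-a,m+a]$. Comparing the lowest and the highest heights that occur on both sides, we find $e\in A_j[-a,a]$. As $\tau-1$ is injective, $e$ is a cycle, so $e\in Z$. Applying $r$ and using Lemma \ref{lem:push}(1), we get $z=r\partial c+(r\tau-1)e\in V$. The claim follows.

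By the claim, $E$ embeds in $\coker M$. We apply Lemma \ref{lem:had}(2), taking for $I$ the rows of the second summand and for $J$ the columns of type (i). We can take $\beta\le\kappa$, and $\log B\le\kappa m$ by Lemma \ref{lem:push}(2). The rank $\rho$ is at most the number of rows, so $\rho\le\kappa qL$. Moreover $\rho=\rho_1+\rk V$ and $\rho_2=\rk V_L$. Since $V\subset Z'+V_L$, we have $\rho-\rho_1-\rho_2\le d_L(i)$. This proves (\ref{eq:est}).

We now let $i$ tend to infinity. Let $\partial'$ be the restriction of $\partial$ to $A_j[-a,T]$, let $\partial_L$ be its restriction to $A_{j+1}[-L,L]$, and let $\pi$ be the projection that forgets the cells with height in $[-a,T]$. As $Z'\cap V_L=A_j[-a,T]\cap V_L$, we have
\[ d_L(i)=\rk A_j[-a,T]-\rk\partial'-\rk\partial_L+\rk(\pi\partial_L). \]
These three maps come from finite matrices over $\Z N$ that do not depend on $i$, and the $N_i$ form a tower in $N$. By L\"uck's approximation theorem \cite{Lu94}, their ranks divided by $q$ converge to the von Neumann ranks. Hence $d_L(i)/q$ converges to
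\[ \delta_L=\dim\mathcal Z'-\dim(\mathcal Z'\cap\mathcal V_L). \]
Here $\mathcal Z'$ and $\mathcal V_L$ are defined like $Z'$ and $V_L$, in the complex $\mathcal N(N)\otimes_{\Z N}C$, and $\mathcal N(N)$ is the group von Neumann algebra. Dividing (\ref{eq:est}) by $qm$ and using $m\to\infty$, we obtain $t_j\le\kappa\delta_L$.

Finally, the union of the $\mathcal V_L$ is the module of all boundaries. The dimension function is additive and continuous along increasing unions \cite[Theorem 6.7]{Lu02}. So $\delta_L$ converges, as $L\to\infty$, to the dimension of the image of $\mathcal Z'$ in $H_j(\mathcal N(N)\otimes_{\Z N}C)$. This is at most $b_j^{(2)}(Y)$.
\end{proof}

Some K\"ahler groups with positive first Betti number have no virtual algebraic fibration, but they map onto a Fuchsian group with finitely generated kernel. The next proposition handles them. Its proof is an instance of the rewiring method of Ab\'ert, Gelander and Nikolov \cite{AGN17}.

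\begin{proposition}\label{prop:rewire} Let $G$ be a finitely presented residually finite group. Let $K\unlhd G$ be a finitely generated subgroup such that $Q=G/K$ is $\Z^2$ or a cocompact Fuchsian group. Then $t_1=0$ for every profinitely cofinal tower.
\end{proposition}

\begin{proof} If $K$ is finite, then for large $i$ the group $G_i$ is the fundamental group of a closed orientable surface, and there is no torsion. So let $K$ be infinite. Take a finite presentation complex $X$ of $G$ with generating set $S\sqcup S'$, where $S$ generates $K$. Choose $\ell\ge2$ such that $t^{-1}st$ is a word of length at most $\ell$ in $S^{\pm1}$ whenever $s\in S$ and $t^{\pm1}\in S'$. Below, $\kappa$ denotes constants that depend only on these choices.

Put $d=[G:G_i]$. The $1$--skeleton of $X_i$ maps onto the Cayley graph $\Delta$ of $G/KG_i$ with respect to $S'$. The fiber over each vertex is a connected graph of $S$--edges. Fix an integer $R\ge1$. Since $Q$ is residually finite and has at least quadratic growth, for large $i$ every $R$--ball in $\Delta$ has at least $R^2/\kappa$ vertices. Since $K$ is infinite, for large $i$ every fiber has at least $R^2$ vertices.

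Choose a maximal set $\Omega$ of vertices of $\Delta$ at mutual distance greater than $2R$. It contains a proportion at most $\kappa/R^2$ of the vertices. Choose a spanning forest of $\Delta$ rooted at $\Omega$, of depth at most $2R$. In each fiber \textit{mark} a maximal set of vertices at mutual distance greater than $2R^2$ in the fiber. A proportion at most $1/R^2$ of the vertices is marked. Let $W\subset X_i$ be the graph made of all vertices and of the following edges:
\begin{itemize}
\item the $S$--edges that lie over $\Omega$;
\item the $S'$--edges that lie over the forest;
\item the $S'$--edges that start at a marked vertex.
\end{itemize}
Then $W$ has at most $d+\kappa d/R^2$ edges.

Consider an $S$--edge with label $s$, and let $w$ be the word read along the forest from its image in $\Delta$ to the root. The identity $s=w(w^{-1}sw)w^{-1}$ shows that the edge is homotopic in $X_i$, relative to its ends, to a path in $W$ of length at most $4R+\ell^{2R}$. Next consider an $S'$--edge with label $t$, and let $u$ be a word in $S^{\pm1}$ of length at most $2R^2$ that leads from its origin to a marked vertex. The identity $t=ut(t^{-1}u^{-1}t)$ replaces the edge by one edge of $W$ and at most $2R^2(\ell+1)$ $S$--edges.

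We obtain a retraction of the $1$--skeleton of $X_i$ onto $W$, homotopic in $X_i$ to the inclusion, which sends edges to paths of length at most $\kappa^R$. Thus $W$ is connected, $b_1(W)\le\kappa d/R^2+1$, and $H_1(X_i;\Z)$ is the quotient of $H_1(W;\Z)$ by the retracted boundaries of the $2$--cells. In the basis of $H_1(W;\Z)$ given by a maximal tree, these relations have norm at most $\kappa^{R+1}$. Lemma \ref{lem:had}(1) gives $t_1\le\kappa/R$, and $R$ is arbitrary.
\end{proof}

We record two reductions for later use. First, a profinitely cofinal tower eventually lies in any given finite index subgroup $H$. It is then a profinitely cofinal tower of $H$, and $[\Z:\chi(G_i)]\to\infty$ for every epimorphism $\chi\colon H\to\Z$. So we are always free to replace $X$ by a finite cover. Second, a closed oriented $2n$--manifold satisfies $\Tor H_j\cong\Tor H_{2n-1-j}$. So for such a manifold it suffices to consider the degrees $j\le n-1$.

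\section{K\"ahler manifolds}\label{sec:kahler}

We now produce the fibrations required by Theorem \ref{thm:crit}. The finiteness assertion in the next proposition goes back to Simpson \cite{Si93}, and was used by Llosa Isenrich and Py \cite{LP24} to construct subgroups of hyperbolic groups with exotic finiteness properties. We include the argument because we also need the assertion on $L^2$--Betti numbers.

\begin{proposition}\label{prop:morse} Let $X$ be a compact K\"ahler manifold of dimension $n\ge2$ with finite Albanese map. Then there is an epimorphism $\chi\colon G\to\Z$ whose infinite cyclic cover $Y$ is homotopy equivalent to a CW complex with finite $(n-1)$--skeleton, and satisfies $b_j^{(2)}(Y)=0$ for $j\le n-1$.
\end{proposition}

\begin{proof} Suppose that a holomorphic $1$--form $\omega$ vanishes along an irreducible subvariety of positive dimension. The Albanese torus of a resolution of this subvariety maps onto a subtorus of $\Alb(X)$ on which $\omega$ vanishes, and this subtorus is nontrivial because the Albanese map is finite. There are only countably many subtori, so some $\omega$ has finitely many zeros. This is an open condition on $\omega$, by semicontinuity of the dimension of the fibers of a proper map. As $\omega\mapsto[\operatorname{Re}\omega]$ is an isomorphism onto $H^1(X;\R)$, we can assume after rescaling that $\chi=[\operatorname{Re}\omega]$ is a primitive integral class.

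Let $F\colon Y\to\R$ be a primitive of $\operatorname{Re}\omega$. It is a proper function. Choose a level set $\Sigma$ of $F$ that contains no zero of $\omega$. Near each zero we have $F=\operatorname{Re}f$ with $f$ holomorphic. Add to $f$ a small generic complex linear function, multiplied by a cutoff function that equals one near the zero and vanishes near $\Sigma$. This turns $F$ into a proper Morse function. Near each of its critical points it is the real part of a holomorphic function, so all critical points of $F$ and of $-F$ have index $n$. Hence, up to homotopy, $Y$ is obtained from the closed manifold $\Sigma$ by attaching $n$--cells.

This proves the first assertion. It also shows that $\Sigma$ is connected, that $\pi_1(\Sigma)$ maps onto $N=\ker\chi$, and that $H_j(\Sigma;\mathcal N(N))$ maps onto $H_j(Y;\mathcal N(N))$ for $j\le n-1$.

Where $\omega$ does not vanish, $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$ are linearly independent. So the restriction of $\operatorname{Im}\omega$ to $\Sigma$ has no zeros. The same is true for a nearby closed $1$--form on $X$ with rational periods. Such a form defines a fibration $\Sigma\to S^1$, and the induced homomorphism $\pi_1(\Sigma)\to\Z$ factors through $N$. By L\"uck's theorem on mapping tori \cite[Theorem 1.39]{Lu02}, all the modules $H_j(\Sigma;\mathcal N(N))$ have dimension zero. The second assertion follows.
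\end{proof}

The next lemma gives two sources of finite Albanese maps. The first is due to Eyssidieux (see \cite{LP24}). The second is close to the argument used in \cite{FV21} for RFRS K\"ahler groups. Recall from \cite{Ag08} that $G$ is \textit{RFRS} if it has a tower, starting at $G_0=G$, such that each map $G_i\to G_i/G_{i+1}$ factors through $H_1(G_i;\Z)/\Tor$.

\begin{lemma}\label{lem:alb} A compact K\"ahler manifold $X$ has a finite cover with finite Albanese map in each of the following cases:
\begin{enumerate}
\item $X$ is an arithmetic quotient of the complex ball, with positive virtual first Betti number;
\item $X$ is aspherical and $G$ is virtually RFRS.
\end{enumerate}
\end{lemma}

\begin{proof} (1) We can assume that the ball carries a nonzero $G$--invariant holomorphic $1$--form $\omega$. The commensurator of $G$ is dense in $PU(n,1)$, which is transitive on unit tangent vectors. Hence no unit vector is annihilated by all the forms $g^*\omega$ with $g$ in the commensurator. By compactness, finitely many of them, say $g_1^*\omega,\dots,g_k^*\omega$, have no common kernel at any point of a compact set whose $G$--translates cover the ball. Let $H\unlhd G$ be a finite index normal subgroup contained in all the groups $g_l^{-1}Gg_l$. The $G$--translates of the forms $g_l^*\omega$ are $H$--invariant and have no common kernel anywhere. So the Albanese map of the cover defined by $H$ is an immersion.

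(2) We can assume that $G$ is RFRS, with tower $G_i$ as in the definition. Let $D\subset X$ be an irreducible subvariety of positive dimension, with resolution $\widetilde D$. The map $\widetilde D\to X$ is not null--homotopic, since $D$ has positive volume. As $X$ is aspherical, the image of $\pi_1(\widetilde D)$ in $G$ is nontrivial, so it lies in $G_i$ but not in $G_{i+1}$ for some $i$. Then $\widetilde D$ lifts to $X_i$, and the lift is nonzero on rational first homology. Hence it is not contracted by the Albanese map of $X_i$. The cover being regular, no component of the preimage of $D$ in $X_i$ is contracted.

For $x\in X$, let $F_i(x)\subset X$ be the image of the Albanese fiber of $X_i$ through a lift of $x$. These are compact analytic sets that decrease with $i$, so they stabilize. By the previous paragraph the stable set is finite. Hence the compact sets of points over which the Albanese fibers of $X_i$ have positive local dimension, which decrease with $i$, have empty intersection. One of them is therefore empty.
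\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kahler}] (1) After passing to a finite cover we have $b_1(G)>0$, and so $b_1(G)\ge2$. If $X$ has a pencil over a hyperbolic orbifold, then $G$ maps onto a cocompact Fuchsian group with finitely generated kernel (see \cite[Section 2]{FV21}). If it has none, Delzant's theorem \cite{De10} says that the Bieri--Neumann--Strebel invariant of $G$ is the whole character sphere. By \cite[Theorem B1]{BNS87}, any epimorphism $G\to\Z^2$ then has finitely generated kernel. In both cases Proposition \ref{prop:rewire} gives $t_1=0$. For a surface the other degrees follow by duality.

(2) Curves have no torsion in homology, so let $n=\dim X\ge2$. Proposition \ref{prop:morse} and Theorem \ref{thm:crit} give $t_j=0$ for $j\le n-1$, and duality gives the rest. The last assertion is Lemma \ref{lem:alb}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)] Cocompact lattices of simplest type in $PU(n,1)$ are those commensurable with the integral unitary group of a suitable hermitian form over a CM field. They have positive virtual first Betti number \cite{Ka77}, \cite[Chapter VIII]{BW00}, and they are residually finite. Now apply Lemma \ref{lem:alb}(1) and Theorem \ref{thm:kahler}(2).
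\end{proof}

\section{Real hyperbolic manifolds}\label{sec:real}

In this section $\G$ is a cocompact lattice of simplest type in $O(n,1)$, with $n\ge4$. That is, $\G$ is commensurable with the integral orthogonal group of a quadratic form over a totally real field. A hyperplane of $\HH^n$ is \textit{rational} if it is defined over that field. We write $\G_P$ for the stabilizer of $P$. We will use the following facts.
\begin{itemize}
\item[(a)] Rational hyperplanes are dense among all hyperplanes. If $P$ is rational then $\G_P$ acts cocompactly on $P$. If two rational hyperplanes $P,P'$ cross, then $\G_P\cap\G_{P'}$ acts cocompactly on $P\cap P'$.
\item[(b)] A finite index subgroup of $\G$ embeds in a right--angled Artin group, and $\G$ virtually retracts onto its geometrically finite subgroups \cite{BHW11}. In particular $\G$ is virtually RFRS \cite{Ag08} and virtually bi--orderable \cite{DT92}.
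\item[(c)] The fundamental group of a closed hyperbolic manifold of dimension at least $3$ has $b_1^{(2)}=0$ \cite[Theorem 1.62]{Lu02}.
\item[(d)] Let $G$ be a bi--ordered group and let $\K$ be the skew field of Malcev--Neumann series over $\Q G$, that is, of series with well--ordered support. Then $b_1^{(2)}(L)=\dim_\K H_1(L;\K)$ for every subgroup $L\le G$. Indeed, the Linnell ring of $G$ is a Hughes--free skew field \cite{JL20}, so it embeds in $\K$ by Hughes' uniqueness theorem \cite{Hu70}.
\end{itemize}

Fix $\chi\colon\G\to\Z$. By (c) we can assume $\chi\neq0$. The vanishing of $b_1^{(2)}(\ker\chi)$ is unaffected by passing to a finite index subgroup, so we can assume that $\G$ is bi--orderable, and in particular torsion--free.

The plan is the following. If $b_1^{(2)}(\ker\chi)\ne0$, a noncommutative Alexander module of $\G$ has a simple quotient. We show that two disjoint hyperplanes cannot both detect this quotient, and that the hyperplanes that do not detect it are numerous enough to kill it. We start with the geometric input. Call two pairs of hyperplanes \textit{linked} if each member of one crosses each member of the other.

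\begin{lemma}\label{lem:pairs} There are a $\G$--invariant family $\mathcal P$ of ordered pairs of rational hyperplanes and a finite index normal subgroup $G\unlhd\G$ with the following properties.
\begin{enumerate}
\item The graph with vertex set $\mathcal P$, whose edges join linked pairs, is connected and has at least one edge.
\item For each $(P,P')\in\mathcal P$ there is a homomorphism $\nu\colon G\to\Z$ that equals $\chi$ on $G_P$ and vanishes on $G_{P'}$.
\end{enumerate}
\end{lemma}

\begin{proof} Fix a rational hyperplane $P$ and a finite generating set $S$ of $\G$. For each $s\in S$ choose a rational hyperplane $Q_s$ that crosses both $P$ and $sP$. Crossing is an open condition. So there are rational hyperplanes $P'$ and $Q_s'$, ultraparallel to $P$ and $Q_s$ respectively, such that $(Q_s,Q_s')$ is linked with both $(P,P')$ and $(sP,sP')$. Let $\mathcal P$ consist of the $\G$--translates of $(P,P')$ and of the pairs $(Q_s,Q'_s)$. Property (1) holds because $S$ generates $\G$.

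The groups $\G_P$ and $\G_{P'}$ are convex cocompact and residually finite, and their limit sets are disjoint. By the Klein--Maskit combination theorem (see \cite{BC08}), they have finite index subgroups $H$ and $H'$ that generate a convex cocompact free product $H*H'$. By (b), a finite index subgroup of $\G$ retracts onto $H*H'$. Compose the retraction with the homomorphism $H*H'\to\Z$ that equals $\chi$ on $H$ and $0$ on $H'$, and call the result $\nu$. Do the same for each $(Q_s,Q_s')$, and let $G$ be a finite index normal subgroup of $\G$ on which all these homomorphisms are defined.

As $H\cap G$ has finite index in $G_P$, we have $\nu=\chi$ on $G_P$. Likewise $\nu=0$ on $G_{P'}$. This proves (2) for the chosen pairs. For their translates, conjugate $\nu$ and use that $\chi$ is defined on all of $\G$.
\end{proof}

Let $G$ be as in the lemma, let $N=G\cap\ker\chi$, and let $\K$ be the skew field of (d) for some bi--order on $G$. The ring $\Lambda=\K[x^{\pm1}]$, with $x$ central, is a principal ideal domain on both sides. Its simple modules are finite dimensional over $\K$. Define
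\[ \iota\colon G\to\Lambda^\times,\qquad \iota(g)=g\,x^{\chi(g)}. \]
For $L\le G$ put $A(L)=H_1(L;\Lambda)$, where $L$ acts by right multiplication through $\iota$. This is a left $\Lambda$--module, finitely generated when $L=G$ or $L=G_P$.

The next lemma is the main point. The invariant used in its proof, the leading term of a Dieudonn\'e determinant, is of the kind that underlies the $L^2$--polytopes of \cite{FL17}.

\begin{lemma}\label{lem:coprime} If $(P,P')\in\mathcal P$, then no simple $\Lambda$--module is a quotient of both $A(G_P)$ and $A(G_{P'})$.
\end{lemma}

\begin{proof} Let $L$ be $G_P$ or $G_{P'}$. Since $n-1\ge3$, facts (a), (c) and (d) give $H_1(L;\K)=0$. The sequence $0\to\Lambda\xrightarrow{x-1}\Lambda\to\K\to0$ then shows that $A(L)=(x-1)A(L)$. So $A(L)$ has no free summand, and therefore has finite length.

Let $\nu$ be as in Lemma \ref{lem:pairs}(2). If $f\in\K^\times$ has leading term $c\,g$, put $c(f)=c$ and $v(f)=\nu(g)$. Because the order is bi--invariant, $c\colon\K^\times\to\Q^\times$ and $v\colon\K^\times\to\Z$ are homomorphisms. Their targets are abelian, so the Dieudonn\'e determinant extends them to homomorphisms on $GL_k(\K)$.

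A $\Lambda$--module $E$ of dimension $k$ over $\K$ has the form $\Lambda^k/\Lambda^k(x-\sigma)$, where $\sigma\in GL_k(\K)$ is the matrix of $x$ in a basis. This matrix is well defined up to conjugation. So $c(E)=c(\sigma)$ and $v(E)=v(\sigma)$ depend only on the isomorphism class of $E$.

For $e\in\{0,1\}$ let $\theta_e$ be the automorphism of $\Lambda$ given by
\[ \theta_e\Big(\sum a_g g\Big)=\sum 2^{\nu(g)}a_gg,\qquad \theta_e(x)=2^{-e}x. \]
Twisting $E$ by $\theta_e$ replaces $\sigma$ by $2^e\theta_e(\sigma)$. This leaves $v(E)$ unchanged and multiplies $c(E)$ by $2^{ek+v(E)}$.

Now $\theta_e$ fixes $\iota(g)$ whenever $\nu(g)=e\chi(g)$. So $\theta_1$ fixes the boundary matrices of the complex that computes $A(G_P)$, and the twist of $A(G_P)$ by $\theta_1$ is isomorphic to $A(G_P)$. If $E$ is a simple quotient of $A(G_P)$, then so are its twists by all powers of $\theta_1$. A module of finite length has only finitely many simple quotients up to isomorphism, so $k+v(E)=0$. In the same way, using $\theta_0$, every simple quotient $E$ of $A(G_{P'})$ has $v(E)=0$. As $k\ge1$, no simple module satisfies both equations.
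\end{proof}

We can now conclude, by a fixed point argument in the manner of Peterson and Thom \cite{PT11}.

\begin{proof}[Proof of Theorem \ref{thm:real}] As a $(\K,\Z G)$--bimodule, $\Lambda$ is a finite direct sum of copies of $\K\otimes_{\Z N}\Z G$. By Shapiro's lemma and (d), we have $b_1^{(2)}(N)=0$ if $A(G)=0$. Suppose then that $A(G)\ne0$, and let $E$ be a simple quotient of it. The group $G$ acts on $E$ through $\iota$.

If $g\in N$ is nontrivial, then $\iota(g)-1=g-1$ is a unit of $\Lambda$. A nonabelian subgroup $L\le G$ contains such an element, so $H_0(L;\Lambda)=0$ and $H^0(L;E)=0$. The universal coefficient theorem over $\Lambda$ then gives
\begin{equation}\label{eq:uct} H^1(L;E)\cong\Hom_\Lambda(A(L),E). \end{equation}
In particular $H^1(G;E)\neq0$. A nontrivial class defines an affine action of $G$ on $E$ without a global fixed point. Each nonabelian subgroup has at most one fixed point.

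Call a rational hyperplane $P$ \textit{good} if $H^1(G_P;E)=0$. In that case $G_P$ has a unique fixed point $p(P)\in E$. The set of good hyperplanes is $G$--invariant, and $p$ is equivariant. If two good hyperplanes cross, the intersection of their stabilizers acts cocompactly on a copy of $\HH^{n-2}$. As $n-2\ge2$ it is nonabelian, so the two hyperplanes have the same fixed point.

By (\ref{eq:uct}) and Lemma \ref{lem:coprime}, every pair in $\mathcal P$ has a good member. By Lemma \ref{lem:pairs}(1), all good members of pairs in $\mathcal P$ therefore have the same fixed point. This point is fixed by $G$, which is a contradiction. So $b_1^{(2)}(N)=0$, and the first assertion is proved.

For the second, $\G$ is virtually RFRS and $b_1^{(2)}(\G)=0$. By Kielak's theorem \cite{Ki20}, a finite index subgroup admits an epimorphism $\chi$ onto $\Z$ with finitely generated kernel. The associated infinite cyclic cover $Y$ is then homotopy equivalent to a complex with finite $1$--skeleton \cite[Theorem A]{Wa65}. The first assertion, applied to that subgroup, gives $b_1^{(2)}(Y)=b_1^{(2)}(\ker\chi)=0$. Now Theorem \ref{thm:crit} gives $t_1=0$.
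\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)] For even $n$, every arithmetic lattice in $O(n,1)$ is of simplest type \cite{VS93}. So $t_1=0$ by Theorem \ref{thm:real}. After passing to an oriented cover, the remaining degrees follow by duality.
\end{proof}

\begin{remarks}
\begin{enumerate}
\item In both cases of Theorem \ref{thm:main} (in dimension greater than two) we have proved more than is stated. There are a finite cover $X'$ and an epimorphism $\chi\colon\pi_1(X')\to\Z$ such that all $t_j$ vanish for every tower of $X'$ with $[\Z:\chi(G_i)]\to\infty$. Thus any tower of $X'$ satisfies the conjecture once its terms are replaced by suitable cyclic covers, and the degrees of these covers may tend to infinity as slowly as we like.
\item By the universal coefficient theorem and \cite{Lu94}, whenever all $t_j$ vanish, the normalized Betti numbers of the $X_i$ over any field converge to the $L^2$--Betti numbers of $X$.
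\end{enumerate}
\end{remarks}

The condition $[\Z:\chi(G_i)]\to\infty$ is essential to our argument, and it is all that separates Theorem \ref{thm:main} from the full conjecture for the manifolds $X'$. We leave the following open.

\begin{question} Does Theorem \ref{thm:crit} remain true for towers in which $[\Z:\chi(G_i)]$ is bounded?
\end{question}

\end{document}
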